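\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcounter{Definition}
\theoremstyle{definition}
\newtheorem{definition}[Definition]{Definition}
\newtheorem{remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[Definition]{Theorem}
\newtheorem{proposition}[Definition]{Proposition}
\newtheorem{lemma}[Definition]{Lemma}

\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\bP}{{\mathbb{P}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cE}{{\mathcal{E}}}

\title{Shift operators and Littlewood's one-sphere problem\\ in dimension at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The converse of Gauss' mean value theorem is studied when only one sphere around each point is available. For $d\geq 4$, a bounded continuous function on the unit ball of $\bR^d$ is shown to be harmonic as soon as its value at each point equals its mean over some sphere centered there. Nothing is assumed about the radii. In these dimensions Littlewood's one-circle problem therefore has a positive answer, whereas in the plane the answer is known to be negative. The hypothesis is read as invariance under an average of shifts with position-dependent step, and the iterates of this average are represented by a random walk. A zero-one law for the walk is obtained from an $L^2$ estimate for superpositions of spheres and from the fact that the spheres used by two walks must cross. The case $d=3$ is not settled.
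\end{abstract}

{\small
\tableofcontents
}

\section{Introduction}

Averaging over small displacements is the most elementary link between the Laplace operator and probability. By Gauss' theorem, a harmonic function equals its mean over every sphere in its domain, and a continuous function with this property is harmonic. It is an old question how many spheres are needed for the converse. In the extreme case a single sphere is given around each point, with a radius that varies from point to point in an unknown way. Littlewood \cite{Lit} asked whether a bounded continuous function on the unit disc with this property must be harmonic. This is the \emph{one-circle problem}, and the same question for the unit ball of $\bR^d$ is the \emph{one-sphere problem}.

In the present paper the one-sphere problem is solved in the affirmative for every $d\geq 4$.\\

\noindent{\bf Literature on the subject}.
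If the function extends continuously to the closed ball, it is harmonic by a maximum principle argument due to Volterra and Kellogg \cite{Kel}. The difficulty thus lies in the possible oscillation at the boundary. Probabilistic methods were applied to it by Baxter \cite{Bax}, Heath \cite{Hea} and Veech \cite{Vee1,Vee2}, mostly for means over solid balls and under lower bounds or regularity assumptions on the radii.

The closest results are those of Hansen and Nadirashvili. They proved that, for means over \emph{solid balls}, one radius per point forces a bounded continuous function to be harmonic \cite{HN1}. They then showed that for \emph{circles} in the plane this is false \cite{HN2}. Means over shells are considered in \cite{HN3}. For spheres in dimension $d\geq 3$ the question was left open (see the surveys \cite{NV,Kuz}), and we do not know of an earlier answer in any such dimension. The obstacle is that one step of the associated random walk has a singular law. A mean over a solid ball gives information on a set of positive volume, and a mean over a sphere does not.

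A related scheme is that of Mazzucchi, Moretti, Remizov and Smolyanov \cite{MMRS}. They approximate diffusion semigroups on manifolds, by means of Chernoff's theorem \cite{Che}, with iterates of an average of shifts. They then identify the iterates with random walks that converge to the diffusion. The spherical mean is the rotation-invariant form of their shift operator. Here, however, the step depends on the position and cannot be sent to zero. The walk is therefore related to the diffusion by an exact identity for Green functions.

Three ideas are borrowed. The embedding of a walk on spheres in Brownian motion is classical \cite{Mul,Bax,Hea}. The continuation of the iteration through transfinite ordinals comes from \cite{HN1}. The use of the Fourier decay of surface measure to handle arbitrary radii goes back to Stein \cite{St1}, and was applied to fractal sets of centers by Mitsis \cite{Mit} and Oberlin \cite{Obe}.\\

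\noindent{\bf Results of this work}.

(a) The main result is theorem \ref{main}. For $d\geq 4$, a bounded continuous function on the unit ball with the one-sphere property is harmonic. The same holds for bounded Borel functions if the radius is a Borel function which is locally bounded away from zero.

(b) The first ingredient is proposition \ref{L2}. The centers of the spheres used by the walk cannot concentrate more than Newtonian capacity allows. For $d\geq 4$ this implies that the spheres, weighted by their squared radii, add up to a function whose square is uniformly integrable. The estimate is uniform over all radius functions and covers all scales at once.

(c) The second ingredient is proposition \ref{crossing}. If two walks spend time in the same region near the boundary, then their spheres cross in a quantitative sense. Together with (b), this shows that two walks confined to disjoint sets reach disjoint parts of the boundary (theorem \ref{zeroone}). That zero-one law implies (a).

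The estimate in (b) is the only step which requires $d\geq4$. We do not obtain the case $d=3$; see remark \ref{three}.\\

\noindent{\bf Structure, notations, and conventions}.
Section \ref{sec2} collects the definitions and the classical facts which are needed. Section \ref{sec3} constructs the random walk. Section \ref{sec4} contains the estimates for families of spheres, and section \ref{sec5} applies them to the one-sphere problem. Four technical proofs are postponed to the appendix (section \ref{app}).

Throughout, $d\geq 3$ and $U$ is the open unit ball of $\bR^d$. We set
$$\rho(x):=1-|x|,\qquad U_h:=\{x\in U \:|\: \rho(x)\leq h\}.$$
The uniform probability measure on the sphere of center $x$ and radius $s$ is $\sigma_{x,s}$, and $\sigma:=\sigma_{0,1}$. We write $\kappa(v):=\int v\,d\kappa$ for a measure $\kappa$, and $\langle v,w\rangle:=\int vw\,dz$. An absolutely continuous measure is identified with its density. A smooth radial probability density $\chi$ supported in $U$ is fixed, and $\chi_\varepsilon(z):=\varepsilon^{-d}\chi(z/\varepsilon)$. The letters $c,C$ denote positive constants that may change from line to line. They depend only on $d$ and $\chi$, and in section \ref{sec5} also on the starting points of the walks.

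\section{Analytic Preliminaries}\label{sec2}

\subsection{Shift operators and the one-sphere property}

In flat space, the Chernoff function of \cite{MMRS} for the generator $\frac12\Delta$ is
$$f\longmapsto \frac1{2d}\sum_{k=1}^d\Big(f(x+\sqrt{dt}\,e_k)+f(x-\sqrt{dt}\,e_k)\Big),$$
where $(e_k)$ is an orthonormal frame. Its average over all frames is
\begin{equation}\label{S}
(S(t)f)(x):=\sigma_{x,\sqrt{dt}}(f).
\end{equation}
The one-sphere problem asks whether the equation $(S(t)f)(x)=f(x)$, known for a single $t=t(x)>0$ at each point, implies $\Delta f=0$.

\begin{definition}
A {\bf radius function} is a map $r:U\to\bR$ with $0<r(x)<\rho(x)$ for all $x$. A bounded Borel function $f:U\to\bR$ has the {\bf one-sphere property} if, for some radius function $r$,
\begin{equation}\label{osp}
f(x)=\sigma_{x,r(x)}(f)\qquad\mbox{for every } x\in U.
\end{equation}
\hfill$\blacksquare$
\end{definition}

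\begin{lemma}\label{selection}
If $f$ is continuous and has the one-sphere property, then \eqref{osp} holds with a Borel radius function.
\end{lemma}
\begin{proof} See the appendix. \end{proof}

From now on a Borel radius function $r$ is fixed. We abbreviate $r_x:=r(x)$ and $\sigma_x:=\sigma_{x,r_x}$.

\subsection{Green functions}

The following facts are standard \cite{PS}. Let $N(z)=c_d|z|^{2-d}$ be the fundamental solution of $-\frac12\Delta$. Newton's formula reads
\begin{equation}\label{newton}
(N*\sigma_{x,s})(z)=c_d\max\{|z-x|,s\}^{2-d}.
\end{equation}
The function
\begin{equation}\label{g}
g_x(z):=N(z-x)-(N*\sigma_x)(z)=c_d\big(|z-x|^{2-d}-r_x^{2-d}\big)^+
\end{equation}
is the occupation density of Brownian motion started at $x$ and stopped on leaving the ball $B(x,r_x)$. It is lower semicontinuous, and $\int g_x\,dz=r_x^2/d$.

Let $G$ be the Green function of $U$ for $\frac12\Delta$, and put $G\mu:=\int G(x,\cdot)\mu(dx)$. Let $P(x,\omega)$ be the Poisson kernel with respect to $\sigma$. For fixed $x\in U$ there is a constant $C_x$ such that
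\begin{equation}\label{G1}
G(x,z)\leq C_x\,\rho(z)\quad\mbox{if }\rho(z)\leq\rho(x)/2,
\qquad\mbox{and}\qquad
\lim_{t\uparrow1}\frac{G(x,t\omega)}{1-t}=c_d'P(x,\omega)
\end{equation}
uniformly in $\omega\in\partial U$, where $c_d'>0$. Moreover
\begin{equation}\label{G2}
\int G(x,t\omega)\,\sigma(d\omega)=c_d\big(\max\{|x|,t\}^{2-d}-1\big),
\qquad\mbox{so that}\qquad
\int_{U_h}G(x,z)\,dz\leq Ch^2
\end{equation}
for all $x\in U$ and $h>0$.

\begin{lemma}\label{boundary}
If $\mu$ is a finite measure on $U$, then $G\mu(t\,\cdot)/(1-t)\to c_d'\int P(x,\cdot)\mu(dx)$ in $L^1(\sigma)$ as $t\uparrow1$.
\end{lemma}
\begin{proof} See the appendix. \end{proof}

\subsection{Two facts from Fourier analysis}

We use the convention $\hat\kappa(\xi)=\int e^{-i\xi\cdot z}\kappa(dz)$. The transform of $\sigma$ is real and radial. Writing $\hat\sigma(\xi)=J(|\xi|)$, one has \cite[Ch. VIII]{St2}
\begin{equation}\label{decay}
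|J(t)|\leq C(1+t)^{-(d-1)/2}.
\end{equation}
For real $v,w\in C_c^\infty(\bR^d)$, polarization of \cite[Prop. 3.4]{DPV} gives
\begin{equation}\label{form}
\cE(v,w):=\int|\xi|^{1/4}\,\hat v\,\overline{\hat w}\,d\xi
=c\iint\frac{(v(z)-v(z'))(w(z)-w(z'))}{|z-z'|^{d+1/4}}\,dz\,dz'.
\end{equation}
In particular $\cE(v,w)\leq0$ if $v,w$ are nonnegative and have disjoint supports.

\section{A probabilistic interpretation of the iterated shift operator}\label{sec3}

\subsection{The random walk and its limit value}

Let $B$ be Brownian motion started at $x_0\in U$, with its augmented natural filtration $(\cF_t)$, and let $\zeta$ be its exit time from $U$. The iterates of the operator $f\mapsto\sigma_x(f)$ are the transition operators of a walk which can be read off the path of $B$. Since the radii may be very small, this walk can converge to an interior point, and it then has to be restarted.

We therefore define stopping times $\tau_\alpha\leq\zeta$ for all countable ordinals $\alpha$. Let $\tau_0:=0$. If $\tau_\alpha<\zeta$, put
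$$X_\alpha:=B_{\tau_\alpha},\qquad \tau_{\alpha+1}:=\inf\{t>\tau_\alpha\:|\:|B_t-X_\alpha|=r(X_\alpha)\},$$
so that $\tau_\alpha<\tau_{\alpha+1}<\zeta$. If $\tau_\alpha=\zeta$, put $\tau_{\alpha+1}:=\zeta$. At a limit ordinal, put $\tau_\alpha:=\sup_{\beta<\alpha}\tau_\beta$. The times $\tau_\alpha<\zeta$ are called {\bf walk times}.

\begin{proposition}\label{walk}
The following facts hold.
\begin{itemize}
\item[(i)] There is a countable ordinal $\alpha^*$ with $\tau_{\alpha^*}=\zeta$ almost surely. The intervals $[\tau_\alpha,\tau_{\alpha+1})$, $\alpha<\alpha^*$, then partition $[0,\zeta)$, and the walk times accumulate at $\zeta$.
\item[(ii)] Let $f$ be a bounded Borel function satisfying \eqref{osp}. Suppose that $f$ is continuous, or that $r$ is bounded away from zero on compact subsets of $U$. Then there is a bounded random variable $F$ such that $\bE[F]=f(x_0)$ and, almost surely, $f(X_\alpha)\to F$ as $\tau_\alpha\uparrow\zeta$.
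\end{itemize}
\end{proposition}

\begin{proof}
(i) The finite numbers $\bE[\tau_\alpha]$ increase strictly until $\tau_\alpha=\zeta$ almost surely. There is no uncountable well-ordered strictly increasing family of reals, so $\alpha^*$ exists. For $t<\zeta$, the least $\beta$ with $\tau_\beta>t$ is a successor $\alpha+1$. Then $\tau_\alpha\leq t<\tau_{\alpha+1}<\zeta$, which proves the remaining assertions.

(ii) By transfinite induction we define $\cF_{\tau_\alpha}$-measurable variables $Y_\alpha$, bounded by $\|f\|_\infty$, such that
$$Y_\alpha=f(X_\alpha)\ \mbox{ on }\{\tau_\alpha<\zeta\},\qquad \bE[Y_\alpha\,|\,\cF_{\tau_\beta}]=Y_\beta\ \mbox{ for }\beta<\alpha.$$
Let $Y_0:=f(x_0)$. Let $Y_{\alpha+1}:=f(X_{\alpha+1})$ on $\{\tau_\alpha<\zeta\}$ and $Y_{\alpha+1}:=Y_\alpha$ elsewhere. The martingale identity follows from \eqref{osp} and the strong Markov property.

If $\alpha$ is a limit ordinal, choose $\alpha_k\uparrow\alpha$ and let $Y_\alpha$ be the limit of the bounded martingale $(Y_{\alpha_k})_k$. On $\{\tau_\alpha<\zeta\}$ we have $X_{\alpha_k}\to X_\alpha$, so $Y_\alpha=f(X_\alpha)$ if $f$ is continuous. Under the other hypothesis this event is empty. Indeed, on it the sequence $(X_k)_{k\in\mathbb N}$ would converge in $U$, while $r(X_k)=|X_{k+1}-X_k|\to0$.

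Put $F:=Y_{\alpha^*}$. Since the filtration is Brownian, $t\mapsto\bE[F\,|\,\cF_t]$ has a continuous version. It equals $f(X_\alpha)$ at each walk time and $F$ at time $\zeta$. This proves (ii).
\end{proof}

\subsection{The walk confined to a set}

Fix $x_0\in U$, a Borel set $A\subset U$ and an integer $n\geq1$. Let $T$ be the first walk time at which $B\in U_{1/n}$. By proposition \ref{walk}(i), $T<\zeta$ almost surely. Let $\vartheta$ be the first walk time not smaller than $T$ at which $B\notin A$, with $\vartheta:=\zeta$ if there is none. Both are stopping times.

\begin{definition}\label{system}
The {\bf confined walk} with data $(x_0,A,n)$ consists of the steps made between $T$ and $\vartheta$. We associate with it the following measures on $U$:
$$\nu:=\sum_{\alpha<\alpha^*}\bP(T\leq\tau_\alpha<\vartheta,\ X_\alpha\in\cdot\,),\qquad
\mu^+:=\bP(B_T\in\cdot\,),\qquad \mu^-:=\bP(\vartheta<\zeta,\ B_\vartheta\in\cdot\,).$$
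Its {\bf occupation density} is $u:=\int g_x\,\nu(dx)$. Its {\bf exit density} $\phi$ is the density of the measure $\bP(\vartheta=\zeta,\ B_\zeta\in\cdot\,)$ with respect to $\sigma$. \hfill$\blacksquare$
\end{definition}

Item (i) below is the identity which relates the walk to the diffusion. It holds whatever the sizes of the steps.

\begin{proposition}\label{identity}
Every confined walk has the following properties.
\begin{itemize}
\item[(i)] $u=G\mu^+-G\mu^-\leq G(x_0,\cdot)$ almost everywhere.
\item[(ii)] $\int\sigma_x(E\setminus A)\,\nu(dx)\leq\mu^-(E)$ for every Borel set $E\subset U$.
\item[(iii)] $\phi=\int P(x,\cdot)\,(\mu^+-\mu^-)(dx)$ almost everywhere, and $0\leq\phi\leq P(x_0,\cdot)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $v\geq0$ be bounded and Borel. The interval $[T,\vartheta)$ is the disjoint union of those $[\tau_\alpha,\tau_{\alpha+1})$ for which $T\leq\tau_\alpha<\vartheta$, and this event belongs to $\cF_{\tau_\alpha}$. The strong Markov property at the times $\tau_\alpha$ gives
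$$\bE\int_T^\vartheta v(B_t)\,dt=\int\langle g_x,v\rangle\,\nu(dx)=\langle u,v\rangle.$$
By the same property at $T$ and $\vartheta$, the left-hand side equals $\langle G\mu^+-G\mu^-,v\rangle$. It is also at most $\langle G(x_0,\cdot),v\rangle$. This proves (i).

The left-hand side of (ii) is $\sum_\alpha\bP(T\leq\tau_\alpha<\vartheta,\ X_{\alpha+1}\in E\setminus A)$. On the event with index $\alpha$ we have $\vartheta=\tau_{\alpha+1}<\zeta$. These events are therefore disjoint, and (ii) follows.

Finally, $\bP(B_\zeta\in\cdot\,)$ has density $P(x_0,\cdot)=\int P(x,\cdot)\mu^+(dx)$, and $\bP(\vartheta<\zeta,\ B_\zeta\in\cdot\,)$ has density $\int P(x,\cdot)\mu^-(dx)$. Subtracting gives (iii).
\end{proof}

\section{Superpositions of spheres}\label{sec4}

\subsection{An $L^2$ estimate valid at all scales}

\begin{proposition}\label{L2}
Let $d\geq4$ and let $\nu$ be a measure on $U$ such that
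\begin{equation}\label{HW}
\int g_x(z)\,\nu(dx)\leq H\quad\mbox{for every }z\in\bR^d,\qquad W:=\int r_x^2\,\nu(dx)<\infty.
\end{equation}
Then the measure $m:=\int r_x^2\,\sigma_x\,\nu(dx)$ has a density, and $\|m\|_2^2\leq CHW$. Moreover, for every $\eta\in(0,1)$ there is a decomposition $m=m^\sharp+m^\flat$ with
\begin{equation}\label{split}
\|m^\sharp\|_2^2\leq C\eta^{1/4}HW,\qquad \|m^\flat\|_3^3\leq C\eta^{-3d}H^2W.
\end{equation}
\end{proposition}

\begin{proof}
For $j\geq1$ put $s_j:=2^{-j}$ and let $\nu_j$ be the restriction of $\nu$ to $\{s_j\leq r<2s_j\}$. It is a finite measure. Define $m_j$ and $W_j$ from $\nu_j$ in the same way as $m$ and $W$ are defined from $\nu$.

(a) \emph{Consequences of \eqref{HW}.} Write $s=s_j$. If $r_y\geq s$ and $|y-x|\leq s/2$, then $g_y(x)\geq c|y-x|^{2-d}$. Hence, for every $x\in\bR^d$,
$$\int_{|y-x|\leq s/2}|y-x|^{2-d}\,\nu_j(dy)\leq CH.$$
In particular $\nu_j$ has no atoms, and every ball of radius $s/2$ has $\nu_j$-measure at most $CHs^{d-2}$. By covering, the last bound also holds for balls of radius $5s$. Since $5/4\leq d-2$, we conclude that
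\begin{equation}\label{frostman}
\int_{|y-x|\leq5s}|y-x|^{-5/4}\,\nu_j(dy)\leq CHs^{d-2-5/4}.
\end{equation}
Next, integrate the first inequality in \eqref{HW} over $B(x,5t)$ and use $\int g_y\,dz=r_y^2/d$. For every $x$ and every $t>0$ this gives
\begin{equation}\label{carleson}
\int_{|y-x|<4t,\ r_y\leq t}r_y^2\,\nu(dy)\leq CHt^d.
\end{equation}

(b) \emph{One scale.} We claim that
\begin{equation}\label{onescale}
\int|s_j\xi|^{1/4}|\hat m_j(\xi)|^2\,d\xi\leq CHW_j.
\end{equation}
Let $s=s_j$ and $0<\varepsilon<s/2$. Take $x,y$ with $r_x,r_y\in[s,2s)$, and put $\ell:=|x-y|$ and
$$K_\varepsilon(x,y):=\cE(\sigma_x*\chi_\varepsilon,\sigma_y*\chi_\varepsilon).$$
If $\ell>5s$, the two functions have disjoint supports, so $K_\varepsilon(x,y)\leq0$ by \eqref{form}. For any $\ell>0$, integrate in polar coordinates and use $|\hat\chi|\leq1$ and \eqref{decay}:
\begin{align*}
|K_\varepsilon(x,y)|&\leq C\int_0^\infty t^{d-1+1/4}\,|J(r_xt)J(r_yt)J(\ell t)|\,dt\\
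&\leq Cs^{1-d}\int_0^\infty t^{1/4}(1+\ell t)^{-(d-1)/2}\,dt=Cs^{1-d}\ell^{-5/4}.
\end{align*}
The last integral converges because $(d-1)/2>5/4$. By Fubini's theorem and \eqref{frostman},
\begin{align*}
\int|\xi|^{1/4}|\hat m_j(\xi)|^2|\hat\chi(\varepsilon\xi)|^2\,d\xi
&=\iint r_x^2r_y^2K_\varepsilon(x,y)\,\nu_j(dx)\nu_j(dy)\\
&\leq Cs^2\cdot s^{1-d}\cdot Hs^{d-2-5/4}\,W_j=CHs^{-1/4}W_j.
\end{align*}
Fatou's lemma, as $\varepsilon\to0$, yields \eqref{onescale}.

(c) \emph{High frequencies.} Define $m^\flat:=\sum_jm_j*\chi_{\eta s_j}$ and $m^\sharp:=m-m^\flat$. Both series for $m$ and $m^\flat$ converge in total variation. For $\xi\neq0$, the Cauchy--Schwarz inequality gives
$$|\widehat{m^\sharp}(\xi)|^2\leq\Big(\sum_j\frac{|1-\hat\chi(\eta s_j\xi)|^2}{|s_j\xi|^{1/4}}\Big)\Big(\sum_j|s_j\xi|^{1/4}|\hat m_j(\xi)|^2\Big).$$
Put $t_j:=\eta s_j|\xi|$. Since $|1-\hat\chi(\xi)|\leq C\min\{1,|\xi|\}$, the first factor is at most
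$$C\eta^{1/4}\sum_j\min\{1,t_j\}^2\,t_j^{-1/4}\leq C\eta^{1/4}.$$
By \eqref{onescale} and Plancherel's theorem, $m^\sharp\in L^2$ and the first bound in \eqref{split} holds.

(d) \emph{Low frequencies.} We have $0\leq m^\flat\leq C\eta^{-d}b$, where $b:=\int r_x^{2-d}\,1_{B(x,2r_x)}\,\nu(dx)$. Expand $b^3$ as a triple integral and order the three radii as $r_{x_1}\geq r_{x_2}\geq r_{x_3}$. The intersection of the three balls has volume at most $Cr_{x_3}^d$. It is empty unless $|x_2-x_1|<4r_{x_1}$ and $|x_3-x_2|<4r_{x_2}$. Integrating over the triples which satisfy all these conditions,
$$\int b^3\,dz\leq C\iiint r_{x_1}^{2-d}\,r_{x_2}^{2-d}\,r_{x_3}^2\ \nu(dx_3)\nu(dx_2)\nu(dx_1).$$
Apply \eqref{carleson} to the integral in $x_3$ and then to the integral in $x_2$. The result is $\int b^3\,dz\leq CH^2W$, which proves the second bound in \eqref{split}.

Finally $\|m^\flat\|_1=W$, so $\|m^\flat\|_2^2\leq\|m^\flat\|_1^{1/2}\|m^\flat\|_3^{3/2}\leq C\eta^{-3d/2}HW$. The choice $\eta=1/2$ gives $\|m\|_2^2\leq CHW$.
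\end{proof}

\subsection{The interaction of two spheres}

The amount of crossing of the spheres attached to $x$ and $y$ is measured by the symmetric kernel
$$k(x,y):=\liminf_{n\to\infty}\ \langle\sigma_x*\chi_{1/n},\sigma_y*\chi_{1/n}\rangle\in[0,+\infty].$$
Suppose that $m_i=\int r_x^2\sigma_x\,\nu_i(dx)$ belongs to $L^2$ for $i=1,2$. Then $m_i*\chi_{1/n}\to m_i$ in $L^2$, and Fatou's lemma gives
\begin{equation}\label{fatou}
\iint r_x^2r_y^2\,k(x,y)\,\nu_1(dx)\nu_2(dy)\leq\langle m_1,m_2\rangle.
\end{equation}

A sphere cannot enter a smaller ball without crossing its boundary. The next lemma is a quantitative form of this fact.

\begin{lemma}\label{two}
If $r_y\leq r_x$, then $\sigma_x(g_y)\leq Cr_y^2\,k(x,y)$.
\end{lemma}
\begin{proof} See the appendix. \end{proof}

We also need to compare a sphere with the ball it bounds. Introduce the probability measure $\lambda_x$ and the function $\psi_x$ by
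$$\lambda_x(dz):=d\,r_x^{-2}g_x(z)\,dz,\qquad\psi_x:=N*\lambda_x-N*\sigma_x.$$

\begin{lemma}\label{compare}
For all $x,y\in U$ the following facts hold.
\begin{itemize}
\item[(i)] $0\leq\psi_x\leq g_x$ and $G\lambda_x=G\sigma_x+\psi_x$.
\item[(ii)] $\lambda_x(g_y)-\sigma_x(g_y)\geq-\sigma_y(g_x)$.
\end{itemize}
\end{lemma}

\begin{proof}
The measure $\lambda_x$ is a mixture of the measures $\sigma_{x,s}$ with $0<s<r_x$. By \eqref{newton}, $N*\sigma_x\leq N*\lambda_x\leq N(\cdot-x)$, which is the first assertion of (i). The function $G(\cdot,z)-N(\cdot-z)$ is harmonic in $U$, so it has the same integral against $\lambda_x$ and $\sigma_x$. This gives the second assertion.

By \eqref{g} and the symmetry of $N$,
$$\lambda_x(g_y)-\sigma_x(g_y)=\psi_x(y)-\sigma_y(\psi_x).$$
Here $\sigma_x(g_y)$ and $\sigma_y(\psi_x)$ are finite, because the potential of a spherical measure is bounded. Now (ii) follows from (i).
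\end{proof}

\section{The one-sphere problem in the unit ball}\label{sec5}

In this section $d\geq4$, and the symbol $o(\cdot)$ refers to the limit $h\to0$.

\subsection{Estimates in a boundary layer}

Consider a confined walk with data $(x_0,A,n)$. Let $\nu^h$ be the restriction of $\nu$ to $U_h$, and define
$$u^h:=\int g_x\,\nu^h(dx),\qquad w^h:=\int_{U\setminus U_h}g_x\,\nu(dx),\qquad m^h:=\int r_x^2\sigma_x\,\nu^h(dx).$$
Thus $u=u^h+w^h$. If $x\in U_h$, then $r_x<h$ and the closed ball of center $x$ and radius $r_x$ lies in $U_{2h}$. Hence $u^h$ and $m^h$ vanish outside $U_{2h}$. By proposition \ref{identity}(i) and \eqref{G2},
\begin{equation}\label{mass}
\int r_x^2\,\nu^h(dx)=d\int u^h\,dz\leq Ch^2\qquad\mbox{for all }h>0.
\end{equation}
By \eqref{G1}, for $h\leq\rho(x_0)/4$,
\begin{equation}\label{height}
u\leq Ch\ \mbox{ almost everywhere on }U_{2h},\qquad u^h\leq Ch\ \mbox{ everywhere}.
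\end{equation}
The second bound holds at every point because $u^h$ is lower semicontinuous, by Fatou's lemma.

Proposition \ref{L2} therefore applies to $\nu^h$, with $H=Ch$ and $W\leq Ch^2$. For small $h$ and every $\eta\in(0,1)$ it gives
\begin{equation}\label{layer}
\|m^h\|_2\leq Ch^{3/2},\qquad\|(m^h)^\sharp\|_2\leq C\eta^{1/8}h^{3/2},\qquad\|(m^h)^\flat\|_3\leq C\eta^{-d}h^{4/3}.
\end{equation}
The measures $\mu^\pm$ are finite and carried by the open ball, so $\mu^\pm(U_h)\to0$. By proposition \ref{identity}(ii),
\begin{equation}\label{bad}
\int_{U\setminus A}m^h\,dz\leq h^2\mu^-(U_{2h})=o(h^2).
\end{equation}

Finally, steps which start far from a layer contribute little to it.

\begin{lemma}\label{skip}
For every $M\geq2$,
$$\limsup_{h\to0}\ h^{-2}\int_{U_h}w^{Mh}\,dz\leq\frac CM,$$
where $C$ does not depend on $M$.
\end{lemma}
\begin{proof} See the appendix. \end{proof}

\subsection{A zero-one law for confined walks}

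Consider now two confined walks, with data $(x_1,A_1,n_1)$ and $(x_2,A_2,n_2)$ and with the same radius function. Their associated objects carry the indices $1$ and $2$. \emph{In this subsection $A_1$ and $A_2$ are disjoint.} We first show that the spheres of the two walks hardly cross near the boundary.

\begin{proposition}\label{upper}
$\langle m_1^h,m_2^h\rangle=o(h^3)$.
\end{proposition}

\begin{proof}
Put $e_i:=m_i^h\,1_{U\setminus A_i}$. Since $A_1\cap A_2=\emptyset$,
$$\langle m_1^h,m_2^h\rangle\leq\langle e_1,m_2^h\rangle+\langle m_1^h,e_2\rangle.$$
By \eqref{layer} and \eqref{bad},
$$\|e_1\|_2\leq Ch^{3/2},\qquad \|e_1\|_{3/2}\leq\|e_1\|_1^{1/3}\|e_1\|_2^{2/3}=o(h^{5/3}).$$
Hence, for fixed $\eta$,
$$\langle e_1,m_2^h\rangle\leq\|e_1\|_2\,\|(m_2^h)^\sharp\|_2+\|e_1\|_{3/2}\,\|(m_2^h)^\flat\|_3\leq C\eta^{1/8}h^3+o(h^3).$$
The other term is bounded in the same way, and $\eta$ is arbitrary.
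\end{proof}

The next step transfers this information from the spheres to the solid balls.

\begin{proposition}\label{crossing}
$\langle u_1^h,u_2^h\rangle=o(h^3)$.
\end{proposition}

\begin{proof}
We have $\langle u_1^h,u_2^h\rangle=\iint\langle g_x,g_y\rangle\,\nu_1^h(dx)\nu_2^h(dy)$. By symmetry between the two walks, it is enough to prove that
$$Z_h:=\iint_{r_y\leq r_x}\langle g_x,g_y\rangle\,\nu_1^h(dx)\nu_2^h(dy)=o(h^3).$$
To this end we estimate from both sides the quantity
$$Q_h:=\iint r_x^2\big(\lambda_x(g_y)-\sigma_x(g_y)\big)\,\nu_1^h(dx)\nu_2(dy)=\langle d\,u_1^h-m_1^h,\,u_2\rangle.$$
The double integral converges absolutely for small $h$. Indeed, $u_1^h$ and $m_1^h$ are integrable functions which vanish outside $U_{2h}$, where $u_2$ is essentially bounded.

(a) \emph{Upper bound.} By lemma \ref{compare}(i),
$$G(d\,u_1^h)=Gm_1^h+\Psi,\qquad\mbox{where }\ \Psi:=\int r_x^2\,\psi_x\,\nu_1^h(dx).$$
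The left-hand side is bounded, and therefore so is $Gm_1^h$. The same lemma and \eqref{height} give $0\leq\Psi\leq h^2u_1^h\leq Ch^3\,1_{U_{2h}}$. Using proposition \ref{identity}(i) and the symmetry of $G$, we obtain
\begin{equation}\label{Qup}
Q_h=\mu_2^+(\Psi)-\mu_2^-(\Psi)\leq Ch^3\mu_2^+(U_{2h})=o(h^3).
\end{equation}

(b) \emph{Lower bound.} Fix $M\geq4$ and let $I(x,y)$ be the integrand of $Q_h$. There are three cases.
\begin{itemize}
\item If $y\in U_{Mh}$ and $r_y\leq r_x$, lemma \ref{two} gives
$$I(x,y)\geq d\,\langle g_x,g_y\rangle-Cr_x^2r_y^2\,k(x,y).$$
\item If $y\in U_{Mh}$ and $r_y>r_x$, use lemma \ref{compare}(ii) and then lemma \ref{two} with $x,y$ exchanged:
$$I(x,y)\geq-r_x^2\,\sigma_y(g_x)\geq-Cr_x^4\,k(x,y)\geq-Cr_x^2r_y^2\,k(x,y).$$
\item If $y\notin U_{Mh}$, we use only $I(x,y)\geq-r_x^2\,\sigma_x(g_y)$.
\end{itemize}
Integrating these inequalities and applying \eqref{fatou}, we find
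\begin{equation}\label{Qdown}
d\,Z_h\leq Q_h+C\,\langle m_1^{Mh},m_2^{Mh}\rangle+\langle m_1^h,w_2^{Mh}\rangle.
\end{equation}

(c) \emph{Conclusion.} For fixed $M$, the first two terms on the right of \eqref{Qdown} are at most $o(h^3)$, by \eqref{Qup} and proposition \ref{upper}. For the third term, \eqref{layer} and \eqref{height} give
$$\langle m_1^h,w_2^{Mh}\rangle\leq Ch^{3/2}\Big(h\int_{U_{2h}}w_2^{Mh}\,dz\Big)^{1/2}.$$
Lemma \ref{skip}, applied with $2h$ and $M/2$, now yields $\limsup_{h\to0}h^{-3}Z_h\leq CM^{-1/2}$. Since $M$ is arbitrary, the proof is complete.
\end{proof}

\begin{theorem}\label{zeroone}
Let $d\geq4$ and let $r$ be any Borel radius function. If two walks are confined to disjoint Borel sets, then their exit densities satisfy $\phi_1\phi_2=0$ almost everywhere on $\partial U$.
\end{theorem}

\begin{proof}
For $M\geq2$ we have $u_1u_2\leq u_1^{Mh}u_2^{Mh}+w_1^{Mh}u_2+u_1w_2^{Mh}$. Proposition \ref{crossing}, \eqref{height} and lemma \ref{skip} give
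$$\limsup_{h\to0}\ h^{-3}\int_{U_h}u_1u_2\,dz\leq\frac CM.$$
Hence this limit is zero.

On the other hand, by proposition \ref{identity} and lemma \ref{boundary}, the functions $u_i(t\,\cdot)/(1-t)$ converge in $L^1(\sigma)$ to $c_d'\phi_i$ as $t\uparrow1$ outside a null set of values of $t$. By \eqref{G1} they are uniformly bounded for such $t$ near $1$. Their product therefore converges in $L^1(\sigma)$ as well. Integration in polar coordinates gives
$$\lim_{h\to0}\ h^{-3}\int_{U_h}u_1u_2\,dz=c\int\phi_1\phi_2\,d\sigma$$
with $c>0$. The assertion follows.
\end{proof}

\subsection{Harmonicity}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $d\geq4$ and let $U$ be the open unit ball of $\bR^d$. Let $f:U\to\bR$ be a bounded Borel function. Suppose that for every $x\in U$ there is a number $r(x)$ such that
$$0<r(x)<1-|x|,\qquad f(x)=\sigma_{x,r(x)}(f).$$
Then $f$ is harmonic in each of the following cases:
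\begin{itemize}
\item[(i)] $f$ is continuous;
\item[(ii)] $r$ is Borel and bounded away from zero on compact subsets of $U$.
\end{itemize}
\end{theorem}

\begin{proof}
By lemma \ref{selection} we may assume that $r$ is Borel in case (i) too. For $x\in U$, let $F_x$ be the variable given by proposition \ref{walk}(ii) for the starting point $x$. Let $\pi_x(\omega,\cdot)$ be a regular conditional law of $F_x$ given $B_\zeta=\omega$. Since the Poisson kernel is positive, it is defined for $\sigma$-almost every $\omega$.

Fix $x_1,x_2\in U$ and $a\in\bR$, and put $A_1:=\{f<a\}$ and $A_2:=\{f>a\}$. Let $\phi_{i,n}$ be the exit density of the confined walk with data $(x_i,A_i,n)$.

As $n\to\infty$, the time $T$ tends to $\zeta$. On the event $\{F_{x_1}<a\}$, the walk started at $x_1$ lies in $A_1$ at all walk times close enough to $\zeta$. Thus $\vartheta=\zeta$ for all large $n$ on this event, almost surely. The same argument applies to the second walk, and we obtain
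$$P(x_1,\omega)\,\pi_{x_1}\big(\omega,(-\infty,a)\big)\leq\sum_n\phi_{1,n}(\omega),\qquad
P(x_2,\omega)\,\pi_{x_2}\big(\omega,(a,\infty)\big)\leq\sum_n\phi_{2,n}(\omega)$$
for almost every $\omega$. By theorem \ref{zeroone}, $\phi_{1,n}\phi_{2,n'}=0$ almost everywhere for all $n,n'$. Consequently, for almost every $\omega$,
\begin{equation}\label{order}
\pi_{x_1}\big(\omega,(-\infty,a)\big)\cdot\pi_{x_2}\big(\omega,(a,\infty)\big)=0\qquad\mbox{for all rational }a.
\end{equation}

Take first $x_1=x_2=x$. Then \eqref{order} says that $\pi_x(\omega,\cdot)$ is a point mass, located at some $\Phi_x(\omega)$. The function $\Phi_x$ is bounded and measurable. For general $x_1,x_2$, \eqref{order} says that $\Phi_{x_1}\geq\Phi_{x_2}$ almost everywhere. Exchanging the two points, we see that $\Phi_x=\Phi_0$ almost everywhere, for each $x\in U$. Therefore
$$f(x)=\bE[F_x]=\int P(x,\omega)\,\Phi_0(\omega)\,\sigma(d\omega)\qquad\mbox{for every }x\in U,$$
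and $f$ is harmonic.
\end{proof}

\begin{remark}\label{three}$\null$\\
{\bf (1)} Some hypothesis such as (i) or (ii) is necessary. The sign of the first coordinate, taken to be zero where that coordinate vanishes, has the one-sphere property and is not harmonic.\\
{\bf (2)} Statement (i) is false for $d=2$ \cite{HN2}.\\
{\bf (3)} The restriction $d\geq4$ enters only through proposition \ref{L2}. Its proof needs an exponent larger than $1$, at most $d-2$ and smaller than $(d-1)/2$; we chose $5/4$. For $d=3$ both upper bounds equal $1$. The argument thus fails at the endpoint, and we leave the case $d=3$ open. \hfill$\blacksquare$
\end{remark}

\section{Proofs of the technical lemmas}\label{app}

\noindent{\bf Proof of Lemma \ref{selection}}.
Since $f$ is continuous, the sets
$$K_n:=\{(x,s)\:|\:x\in U,\ 1/n\leq s\leq\rho(x)-1/n,\ \sigma_{x,s}(f)=f(x)\}$$
are compact. Their projections $E_n\subset U$ are compact and increase to $U$. The function $r_n(x):=\max\{s\:|\:(x,s)\in K_n\}$ is upper semicontinuous on $E_n$. With $E_0:=\emptyset$, define $r:=r_n$ on $E_n\setminus E_{n-1}$. This is a Borel radius function satisfying \eqref{osp}. $\hfill\Box$\\

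\noindent{\bf Proof of Lemma \ref{boundary}}.
For $1/2\leq t<1$ put
$$D_t(x):=\int\Big|\frac{G(x,t\omega)}{1-t}-c_d'P(x,\omega)\Big|\,\sigma(d\omega).$$
By \eqref{G1}, $D_t(x)\to0$ for each $x\in U$. By \eqref{G2}, $D_t(x)\leq C$ uniformly in $x$ and $t$. The $L^1(\sigma)$ distance in the statement is at most $\mu(D_t)$, which tends to zero by dominated convergence. $\hfill\Box$\\

\noindent{\bf Proof of Lemma \ref{two}}.
Write $R:=r_x$, $R':=r_y\leq R$ and $\ell:=|x-y|$. We may assume $\sigma_x(g_y)>0$. Then $|R-\ell|<R'$, which forces $\ell>0$. Hence $R'$ belongs to the open interval $\mathcal I:=(|R-\ell|,R+\ell)$.

Let $z$ have law $\sigma_x$ and put $s:=|z-y|$. In the triangle $xyz$, let $\theta$ and $\beta$ be the angles at $x$ and at $y$. The density of $\theta$ is $c\sin^{d-2}\theta$. The laws of cosines and sines give $s\,ds=R\ell\sin\theta\,d\theta$ and $R\sin\theta=s\sin\beta$. So $s$ takes its values in $\mathcal I$ almost surely, with the continuous density
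\begin{equation}\label{q}
q(s)=c\,\frac{s^{d-2}\sin^{d-3}\beta(s)}{R^{d-2}\,\ell},\qquad\mbox{where }\ \cos\beta(s)=\frac{s^2+\ell^2-R^2}{2s\ell}.
\end{equation}

We claim that
\begin{equation}\label{sine}
\sin\beta(s)\leq\sqrt2\,\sin\beta(R')\qquad\mbox{for }s\in\mathcal I,\ s\leq R'.
\end{equation}
Suppose first that $R'^2\leq|\ell^2-R^2|$. For $s\leq R'$ we then have
$$|\cos\beta(s)|=\frac1{2\ell}\Big(\frac{|\ell^2-R^2|}{s}\pm s\Big),$$
with the sign of $\ell-R$. This function is nonincreasing on $(0,R']$, so \eqref{sine} holds. Suppose next that $|\ell^2-R^2|<R'^2$. Then $0<\cos\beta(R')<R'/\ell$. Since $R'\leq R$, we also have $\cos\beta(R')\leq\ell/(2R')$. Multiplying the two bounds gives $\cos^2\beta(R')\leq1/2$, and \eqref{sine} holds again.

By \eqref{q} and \eqref{sine}, $s^{2-d}q(s)\leq CR'^{\,2-d}q(R')$ for $s\leq R'$. Therefore
\begin{equation}\label{last}
\sigma_x(g_y)\leq c_d\int_0^{R'}s^{2-d}q(s)\,ds\leq CR'^{\,3-d}q(R').
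\end{equation}

It remains to compute $k(x,y)$. The function $\sigma_y*\chi_\varepsilon*\chi_\varepsilon$ has the form $z\mapsto p_\varepsilon(|z-y|)$. Here $p_\varepsilon\geq0$ is supported in $[R'-2\varepsilon,R'+2\varepsilon]$ and $|\partial U|\int p_\varepsilon(s)s^{d-1}ds=1$, where $|\partial U|$ is the area of the unit sphere. Since $q$ is continuous at $R'$,
$$\langle\sigma_x*\chi_\varepsilon,\sigma_y*\chi_\varepsilon\rangle=\int p_\varepsilon(s)q(s)\,ds\ \longrightarrow\ \frac{q(R')}{|\partial U|\,R'^{\,d-1}}=k(x,y).$$
Together with \eqref{last}, this proves the lemma. $\hfill\Box$\\

\noindent{\bf Proof of Lemma \ref{skip}}.
Let $\rho(x)>Mh\geq2h$ and put $E_x:=B(x,r_x)\cap U_h$. If $z\in E_x$, then
$$\rho(x)/2\leq\rho(x)-h\leq|z-x|<r_x<\rho(x).$$
Thus only centers with $r_x>\rho(x)/2$ contribute to $\int_{U_h}w^{Mh}dz$. For them, $E_x$ lies in a shell of thickness $h$ and outer radius $\rho(x)$, on which $g_x\leq Ch\rho(x)^{1-d}$. Consequently
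\begin{equation}\label{crude}
\int_{U_h}g_x\,dz\leq Ch^2.
\end{equation}

Suppose in addition that $\rho(x)\leq1/2$. For $z\in E_x$, let $\theta$ be the angle between $x$ and $z-x$. Then
$$1-2h\leq|z|^2=(|x|+|z-x|)^2-2|x||z-x|(1-\cos\theta)\leq1-\tfrac12\rho(x)(1-\cos\theta).$$
So $1-\cos\theta\leq4h/\rho(x)$, and $E_x$ occupies a fraction at most $C(h/\rho(x))^{(d-1)/2}\leq Ch/\rho(x)$ of the shell. For these centers \eqref{crude} improves to
\begin{equation}\label{fine}
\int_{U_h}g_x\,dz\leq\frac{Ch^3}{\rho(x)}.
\end{equation}

By \eqref{mass}, for every $s>0$,
$$\nu\{x\:|\:s<\rho(x)\leq2s,\ r_x>\rho(x)/2\}\leq4s^{-2}\int r_x^2\,\nu^{2s}(dx)\leq C.$$
Summing \eqref{fine} over $s=2^jMh$, $j\geq0$, shows that the centers with $\rho(x)\leq1/2$ contribute at most $Ch^2/M$.

The remaining centers have $\rho(x)>1/2$ and $r_x>1/4$, and they form a set of finite $\nu$-measure. For each of them $E_x$ is empty when $h$ is small, because $r_x<\rho(x)$. By \eqref{crude} and dominated convergence, their contribution is $o(h^2)$. $\hfill\Box$

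\end{document}
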